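\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\def\C{\mathbf C}\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\P{\mathbf P}
\def\cA{\mathscr A}\def\cF{\mathscr F}\def\cH{\mathscr H}\def\cN{\mathscr N}
\def\cO{\mathscr O}\def\cQ{\mathscr Q}\def\cW{\mathscr W}
\def\g{\mathfrak g}\def\h{\mathfrak h}\def\sH{\mathsf H}\def\e{\varepsilon}
\def\bR{\bar R}\def\bI{\bar I}\def\bS{\bar S}\def\LL{\mathbb L}\def\EE{\mathbb E}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\LGr}{LGr}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Spin}{Spin}
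\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tor}{Tor}
\def\van{\mathrm{van}}

\title[Gushel--Mukai varieties and the Freudenthal series]
{Gushel--Mukai varieties and the Freudenthal series: periods and Torelli theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z\subset\P(V)$ be one of the Legendrian varieties $\Gr(3,6)$, $\OG(6,12)$, $E_7/P_7$. To each Lagrangian subspace $A\subset V$ that avoids $Z$, we attach two Hodge structures, invariant under $\Aut(Z)$, whose Jacobian ring is the Artinian section of $Z$ by $A$. They are those of Gushel--Mukai varieties in the first case and of spin Gushel--Mukai varieties in the second. In the third case they come from singular cubics, and one of them is of Calabi--Yau type with $273$ moduli. In all three cases, we prove that one of the two Hodge structures determines a very general $A$ up to $\Aut(Z)$.
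\end{abstract}

\maketitle

\section{Introduction}

A smooth quadric section of $\Gr(2,5)\subset\P^9$ is an ordinary {\sf Gushel--Mukai} (GM) fivefold. GM varieties of dimensions $3$ to $6$ are obtained in the same way from linear sections of the cone over $\Gr(2,5)$. Each of them has an associated Lagrangian subspace $A\subset\bigwedge^3\C^6$ such that $\P(A)$ does not meet $\Gr(3,6)$ (\cite{DK1}).

Debarre and Kuznetsov proved that the period point of a GM variety depends only on $A$ and on the parity of the dimension (\cite{DK2,DK3}). In odd dimensions, the intermediate Jacobian is also unchanged when $A$ is replaced with its dual $A^\perp$. Periods are therefore invariant under the whole group $\Aut(\Gr(3,6))$, which is not visible on $\Gr(2,5)$. The proofs use Hilbert schemes and birational maps special to GM varieties, and \cite[Remark~1.2]{DK3} points out that no direct argument for the duality was available. It was conjectured in \cite{DIM} that a general intermediate Jacobian determines $A$ up to this group.

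We show that these phenomena come from the Legendrian property of $\Gr(3,6)$, and that they form the first case of a series which ends with $E_7$. For $a\in\{2,4,8\}$, set
\[
n=3a+4,\qquad s=a+2,
\]
and let $Z\subset\P(V)$ be the closed orbit in the following $2n$-dimensional symplectic representation of a simple group $G$.
\[
\begin{array}{c|c|c|c|l}
a&G&V&Z&h_0,\dots,h_s\\ \hline
2&\mathrm{SL}_6&\bigwedge^3\C^6&\Gr(3,6)&1,10,20,10,1\\
4&\Spin_{12}&\C^{32}&\OG(6,12)&1,16,70,112,70,16,1\\
8&E_7&\C^{56}&E_7/P_7&1,28,273,1248,3003,4004,3003,1248,273,28,1
\end{array}
\]
Set $\Gamma=\Aut(Z)$. This is the adjoint group of $G$, extended by the duality when $a=2$. Let $U\subset\LGr(V)$ be the open set of Lagrangians $A$ such that $\P(A)\cap Z=\varnothing$. We identify $V$ with its dual, so that $A$ is also the space of equations of $\P(A)$. If $R$ is the homogeneous coordinate ring of $Z$ and $A\in U$, then
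\[
\bR(A):=R/AR
\]
is an Artinian Gorenstein ring, with the Hilbert function $h_j$ displayed above. Our first result says that it is a Jacobian ring.

\begin{theo}\label{th1}
Let $\e\in\{0,1\}$. There are polarizable rational Hodge structures $\sH^\e_A$ of weight $s/2-\e$, for $A\in U$, which locally form a variation of Hodge structure and have the following properties.
\begin{enumerate}
\item[(a)] The $(p,q)$-part of $\sH^\e_A$ is $\bR(A)_{\e+2q}$. The differential of the period map is the surjection $T_AU=\Sym^2(V/A)\to\bR(A)_2$ followed by multiplication.
\item[(b)] For all $\gamma\in\Gamma$, there is an isomorphism $\sH^\e_{\gamma A}\simeq\sH^\e_A$.
\item[(c)] Let $N$ be the cubic form in $n-1$ variables given by the $3\times3$ determinant, the $6\times6$ Pfaffian, or the Cartan cubic, for $a=2,4,8$ respectively. For $A$ general, $\sH^0_A$ and $\sH^1_A$ are, up to order and Tate twists, the spans of the vanishing cycles in the cohomology of desingularizations of the cubics
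\[
\{x_0Q+N=0\}\subset\P^{n-1},\qquad \{x_0(Q+z^2)+N=0\}\subset\P^{n},
\]
where $Q(x_0,\dots,x_{n-1})$ is the quadratic form such that $A$ is the graph of $-dQ$.
\item[(d)] Let $Y=\Gr(2,5)$ if $a=2$ and $Y=\OG(5,10)$ if $a=4$. A smooth quadric section $X\subset Y$ has an associated Lagrangian $A\in U$. Up to Tate twists, the vanishing cohomologies of $X$ and of the double cover $X^+\to Y$ branched along $X$ are $\sH^1_A$ and $\sH^0_A$ if $a=2$, and $\sH^0_A$ and $\sH^1_A$ if $a=4$.
\end{enumerate}
\end{theo}

The main result is a Torelli theorem, which says that $\Gamma$ accounts for all the symmetries.

\begin{theo}\label{th2}
Let $a\in\{2,4,8\}$ and let $A,A'\in U$.
\begin{enumerate}
\item[(a)] For both values of $\e$, the kernel at $A$ of the differential of the period map of $\sH^\e$ is the tangent space to the orbit $G\cdot A$.
\item[(b)] If the infinitesimal variations of Hodge structure of $\sH^1$ at $A$ and $A'$ are isomorphic, then $A'\in\Gamma\cdot A$.
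\item[(c)] If $A$ is very general and $\sH^1_A\simeq\sH^1_{A'}$ as rational Hodge structures, then $A'\in\Gamma\cdot A$.
\end{enumerate}
\end{theo}

For $E_7$, we get over the $273$-dimensional space $U/\Gamma$ a variation of Calabi--Yau type, with Hodge numbers $(1,273,3003,3003,273,1)$, and a variation with Hodge numbers $(28,1248,4004,1248,28)$ for which generic Torelli holds. For $a=4$, the varieties $X$ and $X^+$ are the ordinary ninefolds and the tenfolds among the {\sf spin GM varieties} of \cite{KP}.

\begin{coro}\label{cor}
\textup{(a)} The period maps of ordinary spin GM ninefolds and of spin GM tenfolds factor through $U/\Gamma$ and have rank $70$ everywhere. A very general spin GM tenfold has the same vanishing Hodge structure as another one if and only if their Lagrangians are conjugate under $\Spin_{12}$.

\textup{(b)} The morphism $\bar\wp\colon\mathbf M^{\rm EPW}_{\rm ndv}/\mathbf r\to\mathbf A_{10}$ of \cite{DK3}, through which the period maps of GM threefolds and fivefolds factor, is generically injective.
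\end{coro}

\begin{rema}
For $\sH^0$, we prove only the local statement, Theorem~\ref{th2}(a). We do not treat spin GM varieties cut out in proper linear sections of $\OG(5,10)$.
\end{rema}

The quadrics containing $Z$ form the Lie algebra of $G$. Viewed as differential operators, they define a holonomic module $M$ over the Weyl algebra of $V$, and we set $\sH_A=M/AM$. This definition is visibly $\Gamma$-invariant, and the spaces $\sH_A$ carry a filtration and a flat connection. The connection is twisted by a square root of $\det(A)$. Since this square root does not exist on $\LGr(V)$, the even and odd parts are irreducible. A single nonzero integral is then enough to embed them in cohomology, and Gorenstein symmetry identifies the filtration with the Hodge filtration. For the Torelli theorem, we recover the ring $\bR(A)$ from the infinitesimal variation and show that $R$ is its universal extension.

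Several ingredients are borrowed. The connection is an algebraic form of the Weil representation (compare \cite{LL}), and the function $\psi$ of Lemma~\ref{psi} is familiar from minimal representations (\cite{KPW,EKP}). The construction resembles the tautological systems of \cite{LSY}. The step from infinitesimal variations to rings is Donagi's symmetrizer method (\cite{Do,DG}). Universal extensions go back to Pinkham and Wahl (\cite{Pi,Wa}), and computations close to those of Section~\ref{normal} appear in \cite{CI}. A different Jacobian ring for hypersurfaces in Grassmannians is studied in \cite{FM,HY}. Categorical dualities for GM and spin GM varieties are proved in \cite{KP}, and Fano varieties of Calabi--Yau Hodge type are the subject of \cite{IM}. A period map on another quotient of a Lagrangian Grassmannian, built from binary cubics, is constructed in \cite{JS}.

Section~\ref{s2} collects facts about $Z$. We construct the flat bundle in Section~\ref{s3} and prove Theorem~\ref{th1} in Section~\ref{s4}. Section~\ref{s5} is algebraic and independent of these two sections; it recovers $A$ from $\bR(A)$. Theorem~\ref{th2} and its corollary are proved in Section~\ref{s6}.

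\section{Freudenthal varieties and Lagrangian subspaces}\label{s2}

We work over $\C$.

\subsection{Geometry of $Z$}\label{facts}
Write $R=S/I$, with $S=\Sym V$, and let $\widehat Z\subset V$ be the cone over $Z$. We use the following standard facts (see \cite{LM1,LM2} and \cite[Chapter~3]{BK}).

\begin{enumerate}
\item[(Z1)] The ring $R$ is a normal Gorenstein Koszul domain of dimension $n$, and $\omega_Z=\cO_Z(s-n)$. The ideal $I$ is generated by $I_2$, which is the Lie algebra $\g\subset\mathfrak{sp}(V)=\Sym^2V$ of $G$.
\item[(Z2)] The representation $V$ is minuscule and $T_Z$ is an irreducible homogeneous bundle. The nonzero $G$-orbits in $V$ have dimension $n$, $5a+5$, or $2n-1$. The only one of dimension $n$ is $\widehat Z\smallsetminus\{0\}$.
\item[(Z3)] There are Darboux coordinates $x_0,\dots,x_{n-1},\xi_0,\dots,\xi_{n-1}$ in which $\widehat Z$ is the closure of the graph $\{\xi=d\varphi\}$, where $\varphi=N(x_1,\dots,x_{n-1})/x_0$. In particular, $\widehat Z$ is Lagrangian.
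\item[(Z4)] The Lie algebra $\h$ of linear vector fields that kill $N$ is semisimple and acts irreducibly on $\C^{n-1}$. The singular locus of $\{N=0\}\subset\P^{n-2}$ is the Severi variety, smooth of codimension $a+2$. Near each of its points, $N$ is a nondegenerate quadratic form in $a+2$ local coordinates.
\end{enumerate}

The numbers $h_j$ follow from Weyl's dimension formula. Elements of $\Gamma$ act linearly and normalize $\g$, hence preserve the symplectic form up to a scalar. The stabilizer $\widetilde\Gamma$ of $Z$ in $\Sp(V)$ therefore surjects onto $\Gamma$.

\subsection{Lagrangian subspaces}
For $A\in U$, any basis of $A$ is a regular sequence in $R$. The socle of $\bR(A)$ is in degree $s$, so that $h_j=h_{s-j}$, and $d:=\sum h_j$ is the degree of $Z$. Set $D=\LGr(V)\smallsetminus U$.

\begin{lemm}\label{disc}
The set $D$ is an irreducible hypersurface. The Lagrangians that contain two distinct points of $Z$ form a set of codimension at least $2$.
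\end{lemm}

\begin{proof}
Containing a given point of $\P(V)$ is a condition of codimension $n$, and $\dim(Z)=n-1$. The incidence variety is irreducible, hence $D$ is irreducible and $D\ne\LGr(V)$. A line in $\LGr(V)$ consists of the Lagrangians containing an isotropic space $A_0$ of dimension $n-1$. They sweep out $\P(A_0^\perp)=\P^n$, which meets $Z$. Thus $D$ meets every line and is a hypersurface. Finally, pairs of orthogonal points of $Z$ depend on $2n-3$ parameters, and containing a given isotropic $2$-plane has codimension $2n-1$.
\end{proof}

\section{A flat bundle on the Lagrangian Grassmannian}\label{s3}

\subsection{A module over the Weyl algebra}
Let $\cW$ be the algebra generated by $V$ with relations $vw-wv=\langle v,w\rangle$. In the coordinates (Z3), it is the algebra of polynomial differential operators, with $\xi_i=\partial_i$. It is filtered by degree, with $\gr\cW=S$, and graded by parity. Symmetrization identifies $\Sym^2V$ with a Lie subalgebra $\mathfrak{sp}(V)\subset\cW$, which acts on $V$ by commutators. We set
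\[
M:=\cW/\cW\g=M^0\oplus M^1
\]
and denote by $M_{\le k}$ the induced filtration.

\begin{lemm}\label{psi}
The function $\psi=x_0^{-s/2}e^{\varphi}$ is killed by $\g$. Moreover, $\gr M=R$.
\end{lemm}

\begin{proof}
Give $x_0,x_i,\xi_i,\xi_0$ the weights $3,1,-1,-3$, where $i\ge1$. This grades $\g$, and $\g_{-k}$ is dual to $\g_k$. By inspection of the quadrics of nonnegative weight that vanish on $\{\xi=d\varphi\}$, we get $\g=\g_2\oplus\g_0\oplus\g_{-2}$, with the following description.

The space $\g_2$ is spanned by the operators $x_0\partial_i-\partial_iN$, which kill $\psi$. The space $\g_0$ consists of the operators
\[
cx_0\partial_0+L+\tfrac12(c+\tr L),
\]
where $L$ is a linear vector field in $x_1,\dots,x_{n-1}$ such that $LN=cN$. Since $\h$ is semisimple, $\tr L=c(n-1)/3$. The constant term is therefore $cs/2$, and these operators kill $\psi$.

Let $y\in\g_{-2}$ and write $y\psi=P\psi$. Since $[\g_2,y]\subset\g_0$, the function $P\psi$ is killed by $\g_2$, so $P$ depends only on $x_0$. It follows that $[L,y]\psi=(LP)\psi=0$ for all $L\in\h$. As $[\h,\g_{-2}]=\g_{-2}$, the first statement is proved.

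In particular, $M\ne0$. By (Z1), $\gr M$ is a quotient of the $n$-dimensional domain $R$. It has dimension at least $n$ by Bernstein's inequality, hence it is equal to $R$.
\end{proof}

For $A\in U$, we set
\[
\sH_A:=M/AM=\sH^0_A\oplus\sH^1_A .
\]
The elements of $A$ commute, so there is a filtered Koszul complex $\bigwedge^\bullet A\otimes M$. Its graded complex is a resolution of $\bR(A)$. Therefore,
\begin{equation}\label{strict}
\gr\sH_A=\bR(A),\qquad \sH_A=M_{\le k}/AM_{\le k-1}\quad\text{for all }k\ge s .
\end{equation}
These spaces are the fibers of a filtered vector bundle $\cH=\cH^0\oplus\cH^1$ on $U$, the cokernel of $\cA\otimes M\to\cO\otimes M$, where $\cA$ is the tautological bundle.

\subsection{The connection}\label{conn}
Let $\widehat{\LGr}$ be the variety of pairs $(A,\omega)$ with $\omega\in\det(A)\smallsetminus\{0\}$. It is homogeneous under $\Sp(V)$. It is simply connected, because $\LGr(V)$ is and $c_1(\cA)$ generates $H^2(\LGr(V),\Z)$. Let $\widehat U$ be the preimage of $U$. We still write $\cH$ for the pullback of $\cH$ to $\widehat U$.

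For $q\in\mathfrak{sp}(V)$, let $\tau_q$ be the vector field on $\widehat{\LGr}$ with flow $\exp(-t\ad q)$.

\begin{lemm}\label{flat}
The formula $\nabla_{\tau_q}=\tau_q\otimes1+1\otimes q$ defines a $\widetilde\Gamma$-invariant flat connection on $\cH^\e$ over $\widehat U$. The operator $\nabla_{\tau_q}$ raises the filtration by $2$ and induces on $\bR(A)$ the multiplication by $q$. The monodromy along the fibers of $\widehat U\to U$ is $-1$.
\end{lemm}

\begin{proof}
These operators define an action of $\mathfrak{sp}(V)$ on $\cO\otimes M$. It preserves $\cA M$ because $\cA$ is a homogeneous subbundle of $\cO\otimes V$. If $q$ stabilizes $A$, there are $a_i\in A$ and $v_i\in V$ such that
\[
q=\tfrac12\sum(a_iv_i+v_ia_i)=\sum a_iv_i+\tfrac12\tr(\ad q|_A).
\]
Thus $q$ acts on $\sH_A$ by the scalar $\frac12\tr(\ad q|_A)$. This scalar is zero when $\tau_q$ vanishes at $(A,\omega)$, so the connection is well defined. It is flat because it comes from a Lie algebra action. The same formula shows that the flat sections along the fiber $\{(A,c\omega)\mid c\in\C^*\}$ are the $c^{1/2}m$, for $m\in\sH_A$. The other statements follow from the definition.
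\end{proof}

\subsection{Irreducibility}
Let $T$ be the monodromy of a small loop around a general point of the preimage of $D$.

\begin{prop}\label{irr}
The local system of flat sections of $\cH^\e$ is irreducible, and $T$ acts nontrivially on it.
\end{prop}

\begin{proof}
Since $\widehat{\LGr}$ is simply connected and $D$ is irreducible, the conjugates of the small loop generate $\pi_1(\widehat U)$. Some loop acts by $-1$. Hence $T$ acts nontrivially on every nonzero subquotient of the local system. It remains to show that, given a local subsystem, $T$ acts trivially on it or on the quotient.

Let $A_0$ be a general isotropic subspace of dimension $n-1$. By Kleiman's theorem, it cuts out $d$ reduced points on $Z$, with coordinate ring $R'=R/A_0R$. For $k\ge s$, evaluation at these points identifies $R'_k$ with $\C^d$. Choose general $v,w\in A_0^\perp$ with $\langle v,w\rangle=1$, and set $A_t=A_0+\C(v+tw)$. The values $t_1,\dots,t_d$ for which $v+tw$ vanishes at one of the points are distinct by Lemma~\ref{disc}. This affine line is an orbit of the flow of $w^2/2$, so it lifts to $\widehat{\LGr}$, and $\nabla=\partial_t+w^2/2$ on it.

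For $k\ge s$ of parity $\e$, let $\cF_k$ be the extension of $\cH^\e$ across the $t_i$ generated, inside the meromorphic sections, by $M^\e_{\le k}$. Then $\nabla\cF_k\subset\cF_{k+2}$, and $\cF_{k+2}/\cF_k$ is a quotient of
\[
\operatorname{Coker}\bigl(v+tw\colon R'_{k+1}[t]\to R'_{k+2}[t]\bigr)=\bigoplus_i\C[t]/(t-t_i).
\]
Hence $\nabla$ has at most a simple pole on $\cF_k$ at $t_i$, with residue of rank at most $1$. The singularity being regular, a local subsystem extends to a subbundle of $\cF_k$ near $t_i$. The residue is then block triangular, so one of its two diagonal blocks is zero. The connection on that subbundle or quotient has no pole, and $T$ acts trivially on it.
\end{proof}

\section{Hodge structures}\label{s4}

Let $\cQ$ be the space of quadratic forms in $x_0,\dots,x_{n-1}$. For $Q\in\cQ$, let $A_Q$ be the Lagrangian spanned by the forms $\xi_i+\partial_iQ$. It is the image of the span of the $\xi_i$ by $\exp(-\ad Q)$. In this way, $\cQ$ is an open subset of $\LGr(V)$ and lifts to $\widehat{\LGr}$. On it, the covariant derivative in the direction $q\in\cQ$ is $\partial_q+q$.

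\subsection{A family of cubics}\label{cubics}
Fix $\e$. Choose $\delta\in\{0,1\}$ such that $n+\delta+\e-s/2$ is even, and set $r=n-1+\delta$. When $\delta=1$, we add a variable $z$. The function
\[
f=Q+\varphi+\delta z^2
\]
is homogeneous of degree $2$ in $r+1$ variables. Let $g$ be its restriction to $\C^r=\{x_0=1\}$ and set
\[
C_Q=\{g=0\}\subset\C^r,\qquad \overline C_Q=\{x_0f=0\}\subset\P^r .
\]
By Euler's formula, the singular points of $C_Q$ correspond to the points of $\P(A_Q)\cap Z$ where $x_0\ne0$.

Assume that the quadric $\{Q(0,x)=0\}$ is transverse to the Severi variety. The singular locus of $\overline C_Q$ at infinity is
\[
\Sigma=\{x_0=dN=Q+\delta z^2=0\}.
\]
By (Z4), near a point of $\Sigma$, the cubic has the equation
\begin{equation}\label{local}
x_0u+u_1^2+\dots+u_{a+2}^2=0,
\end{equation}
where $u=Q+\delta z^2$ and $x_0,u,u_1,\dots,u_{a+2}$ are part of a coordinate system. Blow up $\Sigma$ in $\P^r$. Let $E$ be the exceptional divisor and let $\widetilde C_Q$ be the strict transform of $\overline C_Q$. When $A_Q\in U$, these are smooth divisors meeting transversely.

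If $Q$ is a general form in $x_1,\dots,x_{n-1}$ alone, the transversality assumption holds and $C_Q$ has a node at the origin. By Lemma~\ref{disc} and the irreducibility of the incidence variety, at a general point of $D$ the assumption holds and $\widetilde C_Q$ has exactly one node, away from $E$. Consequently,
\begin{equation}\label{PL}
T=1\ \text{ on }H^*(E)\text{ and }H^*(E\cap\widetilde C_Q),\qquad
\operatorname{rank}(T-1)\le1\ \text{ on }H^{r-1}(\widetilde C_Q).
\end{equation}
The {\sf vanishing cycles} of Theorem~\ref{th1}(c) are the monodromy translates of the vanishing cycle of this node.

Fix a dense Zariski open set $\cQ^\circ\subset\cQ\cap U$ over which the assumption holds and all these families are topologically locally trivial. The bundle $\cH^\e$ is still irreducible on $\cQ^\circ$, because $\cQ^\circ\times\C^*$ is Zariski open in $\widehat U$ and the second factor contributes only the scalar $-1$.

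\subsection{The map to cohomology}
Let $P\in\C[x_0^{\pm1},x_1,\dots,x_{n-1}]$ be homogeneous, with $\deg P+r+1=2k>0$. We set
\[
\rho(P)=(-1)^k(k-1)!\left[\frac{P|_{x_0=1}\,d\mathrm{vol}}{g^k}\right]\in H^r(\C^r\smallsetminus C_Q,\C)
\]
and extend $\rho$ linearly. If instead $\deg P+r=2k>0$, then
\begin{equation}\label{exact}
\rho(\partial_iP+P\partial_if)=0\qquad\text{for }0\le i\le n-1.
\end{equation}
Indeed, this class is a multiple of that of $\partial_i(P/f^k)\,d\mathrm{vol}$, which is exact for $i\ge1$. For $i=0$, use that $P/f^k$ is homogeneous of degree $-r$: Euler's formula writes $x_0\partial_0(P/f^k)$ as a divergence in the other $r$ variables.

For $m\in M$, write $m\psi=P_me^\varphi$. If $m\in M^\e_{\le s+2}$, the homogeneous components of $P_m$ have degrees congruent to $\e-s/2$ modulo $2$ and at least $-3s/2-2$. Since $n-3s/2-2>0$, the class $\rho(P_m)$ is defined. The element $\xi_i+\partial_iQ$ of $A_Q$ acts on $P_m$ as $\partial_i+\partial_if$. By \eqref{strict} and \eqref{exact}, we obtain a map
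\[
\Phi\colon\sH^\e_{A_Q}\longrightarrow H^r(\C^r\smallsetminus C_Q,\C),\qquad m\longmapsto\rho(P_m).
\]
The Gauss--Manin derivative of $\rho(P)$ in the direction $q$ is $\rho(qP)$. As $M_{\le s}$ generates $\cH$, the map $\Phi$ is horizontal over $\cQ^\circ$.

\begin{lemm}\label{inj}
The map $\Phi$ is injective over $\cQ^\circ$.
\end{lemm}

\begin{proof}
By irreducibility, it is enough to show that $\Phi\ne0$. The class $\Phi(x_0^\e)$ is a nonzero multiple of $[d\mathrm{vol}/g^k]$, where $2k=\e-s/2+r+1\le r$. Take $Q=Q_0-tx_0^2$, where $Q_0$ is a nondegenerate form in $x_1,\dots,x_{n-1}$. For $t=0$, the cubic has a node at the origin. The integral of $d\mathrm{vol}/dg$ over its vanishing cycle is $t^{r/2-1}b(t)$, with $b$ holomorphic and $b(0)\ne0$. The integral of $d\mathrm{vol}/g^k$ over the tube around this cycle is a nonzero multiple of the $(k-1)$-st derivative of that function. It is nonzero for small $t\ne0$, because $k\le r/2$. It stays nonzero for nearby forms $Q$, some of which are in $\cQ^\circ$.
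\end{proof}

For $j\equiv\e\pmod 2$, set
\[
k(j)=\tfrac12(r+1-s/2+j),\qquad p(j)=r+1-k(j).
\]
Let $\EE$ be the image of $H^r(\P^r\smallsetminus\overline C_Q,\Q)$ in $H^r(\C^r\smallsetminus C_Q,\Q)$.

\begin{lemm}\label{level}
We have $\Phi\bigl((\sH^\e_{A_Q})_{\le j}\bigr)\subset F^{p(j)}\EE_\C$.
\end{lemm}

\begin{proof}
The $x_i$ generate $\bR(A_Q)$, so it is enough to consider $\Phi(P)$ for a homogeneous polynomial $P(x)$ of degree $j$. With $k=k(j)\ge s/2$, this class is represented by a multiple of
\[
P\,x_0^{k-s/2}\,\Omega/(x_0f)^k,
\]
where $\Omega$ generates $\omega_{\P^r}(r+1)$. This form is regular on $\P^r\smallsetminus\overline C_Q$.

We use Saito's Hodge filtration $F_\bullet$ on $\cO(*\overline C_Q)$, through the following properties (\cite{Sa}). Vector fields map $F_i$ to $F_{i+1}$. A global section of $\omega_{\P^r}\otimes F_{k-1}$ has its class in $F^{r+1-k}H^r(\P^r\smallsetminus\overline C_Q)$. Finally, $F_{c-1}=\cO(c\overline C_Q)$ near any point where the minimal exponent is at least the integer $c\ge1$.

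At smooth points of $\overline C_Q$, our form is thus a section of $\omega_{\P^r}\otimes F_{k-1}$. Along $\Sigma$, the minimal exponent of the left side $\theta$ of \eqref{local} is $(a+4)/2>s/2$, so $\theta^{-s/2}\in F_{s/2-1}$. The function $x_0^{k-s/2}\theta^{-k}$ is a constant multiple of $\partial_u^{\,k-s/2}(\theta^{-s/2})$, hence lies in $F_{k-1}$. The lemma follows.
\end{proof}

\subsection{The Hodge filtration}

\begin{prop}\label{hodge}
The image of $\Phi$ is the complexification of a pure polarizable rational subvariation $\LL\subset\EE$ of weight $r+1$, and
\[
\Phi\bigl((\sH^\e_{A_Q})_{\le j}\bigr)=F^{p(j)}\LL_\C .
\]
The variation $\LL(1)$ is isomorphic to the span of the vanishing cycles in $H^{r-1}(\widetilde C_Q,\Q)$.
\end{prop}

\begin{proof}
Call this image $\LL_\C$. Since $H^r(\C^r\smallsetminus C_Q)\simeq H^{r-1}(C_Q)(-1)$, the weights of $\EE$ are at least $r+1$. By the weight spectral sequence of the divisor $\widetilde C_Q+E$, the variation $W_{r+1}\EE$ is a subquotient of $(H^{r-1}(\widetilde C_Q)\oplus H^{r-1}(E))(-1)$, and $\EE/W_{r+1}\EE$ is a subquotient of $H^{r-2}(E\cap\widetilde C_Q)(-2)$.

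The local system $\LL_\C$ is irreducible and $T$ acts nontrivially on it. By \eqref{PL}, it lies in $W_{r+1}\EE_\C$ and it is the only composition factor on which $T\ne1$. It is spanned by the translates of the line $(T-1)W_{r+1}\EE_\C$, so it is defined over $\Q$. A polarizable variation is semisimple and its isotypic components are subvariations (\cite[1.12--1.13]{De}). Hence $\LL$ is a subvariation. It is isomorphic to the only factor of $H^{r-1}(\widetilde C_Q)(-1)$ on which $T\ne1$, which is the span of the vanishing cycles by the Picard--Lefschetz formula.

Let $d_j$ and $d'_j$ be the dimensions of $(\sH^\e_{A_Q})_{\le j}$ and $F^{p(j)}\LL_\C$. Lemmas~\ref{inj} and~\ref{level} give $d_j\le d'_j$ for all $j$. Since $h_i=h_{s-i}$ and $s$ is even, we have $d_j+d_{s-2-j}=\operatorname{rank}\LL$. Since $p(j)+p(s-2-j)=r+2$, Hodge symmetry gives $d'_j+d'_{s-2-j}=\operatorname{rank}\LL$. Therefore $d_j=d'_j$.
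\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{th1}(a)--(c)}]
The rational structure and a polarization of $\LL$ are invariant under $\pi_1(\cQ^\circ)$ and under $-1$, so they extend to the local system of $\cH^\e$ on $\widehat U$. Together with the filtration, they define a polarized variation on the Zariski open set $\cQ^\circ\times\C^*$. The local monodromy along its complement in $\widehat U$ is trivial, so the variation extends to $\widehat U$ (\cite[Theorem~9.5]{Gr}). By continuity, its Hodge filtration is everywhere the given filtration. Changing $\omega$ only rescales the rational structure of $\sH^\e_A$.

On the $j$-th graded piece, we have $p-q=s/2-j$. After a Tate twist, (a) follows from \eqref{strict} and Lemma~\ref{flat}, and (c) from Proposition~\ref{hodge}.

The group $\widetilde\Gamma$ preserves the filtration and the connection. By Schur's lemma, a rational structure on an absolutely irreducible local system is unique up to a scalar. This proves (b).
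\end{proof}

\subsection{GM and spin GM varieties}
Assume $a\in\{2,4\}$. Let $y=(y_1,\dots,y_{a+1})$ be the variables in the last column of the matrix that defines $N$, and let $x'$ be the other $2a+2$ variables. Then $N=\sum y_iN_i(x')$, where the $N_i$ are, up to sign, $2\times2$ minors or $4\times4$ Pfaffians. The map
\[
x'\longmapsto\bigl(1:x':N_1(x'):\dots:N_{a+1}(x')\bigr)
\]
parameterizes the big cell of $Y\subset\P^{n-1}$.

Let $\xi'$ and $\eta$ be the coordinates conjugate to $x'$ and $y$. We view $V$ as a cotangent bundle, with base coordinates $(x_0,x',\eta)$ and fiber coordinates $(\xi_0,\xi',-y)$. By (Z3), the Lagrangian variety $\widehat Z$ projects onto the cone over $Y$ and is invariant under scaling of the fibers. It is therefore the conormal variety of that cone.

The Lagrangian {\sf associated} with a quadric section $X=Y\cap\{Q'=0\}$ is the graph of $-dQ'$ in this cotangent bundle. It lies in $U$ exactly when $X$ is smooth. For $a=2$, this is the construction of \cite[Theorem~3.6]{DK1}, up to the action of $\Gamma$. Indeed, in the splitting $\bigwedge^3\C^6=\bigwedge^2\C^5\oplus\bigwedge^3\C^5$, the decomposable vectors form the conormal variety of the cone over $\Gr(2,5)$.

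\begin{proof}[Proof of Theorem~\textup{\ref{th1}(d)}]
For $Q$ general, let $Q'(x_0,x',\eta)$ be the critical value of $Q+\sum\eta_iy_i$ as a function of $y$. Then $A_Q$ is the graph of $-dQ'$, so $Q'$ is general. Completing the square in $y$, we get coordinates on $\C^r$ in which
\[
g=Q'\bigl(1,x',N_1(x'),\dots,N_{a+1}(x')\bigr)+w_1^2+\dots+w_c^2,\qquad c=a+1+\delta .
\]
The integer $c$ is even exactly when $(a,\e)=(2,1)$ or $(4,0)$.

Let $b$ be a polynomial with smooth zero set. In $\{uv+b=0\}$, the divisor $\{u=0\}$ is $\{b=0\}\times\C$, and its complement is the product of $\C^*$ with an affine space. The Gysin map
\[
H^i(\{b=0\})(-1)\longrightarrow H^{i+2}(\{uv+b=0\})
\]
is therefore an isomorphism for $i\ge1$. Removing squares in pairs, we identify $H^{r-1}(C_Q)$ with a Tate twist of the middle cohomology of the part of $X$ (if $c$ is even) or $X^+$ (if $c$ is odd) over the big cell. The group $\mathrm O(c)$ has two components, and this identification depends on the coordinates $w_i$ only through a sign.

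The lowest weight part of this cohomology is the image of the cohomology of $X$ or $X^+$. Classes coming from $Y$ vanish on the big cell. So, up to a Tate twist and a quadratic character, $\LL$ is a subquotient of the variation $H_\van(X)$ or $H_\van(X^+)$.

The variation $H_\van(X)$ is irreducible by Lefschetz theory, hence it is the twist of $\LL$. Its rank is thus $20$ or $142$. The relation $\chi(X^+)=2\chi(Y)-\chi(X)$ shows that the rank of $H_\van(X^+)$ exceeds this by the middle Betti number of $Y$, which is $2$. The resulting numbers $22$ and $144$ are the ranks of $\LL$ for $c$ odd, so we have an isomorphism in that case too. These isomorphisms of variations extend from general to all smooth $X$.
\end{proof}

\begin{rema}
For $a=2$, this gives a proof of the duality of \cite{DK3} for fivefolds without birational geometry. The vanishing cycles generate $H^5(X,\Z)$ and are conjugate up to sign. An element of $\widetilde\Gamma$ preserves $D$, so its action on $\cH^1$ can be rescaled to send one vanishing cycle to another. It then preserves the lattice and, by the Picard--Lefschetz formula, the intersection form. Ordinary GM fivefolds with $\Gamma$-conjugate Lagrangians thus have isomorphic principally polarized intermediate Jacobians.
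\end{rema}

\section{Reconstruction of the Lagrangian}\label{s5}

Let $A,A'\in U$ and write $\bR=\bR(A)$ and $\bR'=\bR(A')$. Set $\bS=\Sym(V/A)$ and $\bR=\bS/\bI$. Since $A$ is spanned by a regular sequence in $R$, we have $\bI=I/AI$. The goal of this section is the following result.

\begin{theo}\label{recon}
Assume that there are linear isomorphisms $u_j\colon\bR_j\to\bR'_j$, for $j=1,2,3$, such that $u_3(ql)=u_2(q)u_1(l)$ for all $q\in\bR_2$ and $l\in\bR_1$. Then $A'\in\Gamma\cdot A$.
\end{theo}

\subsection{Symmetrizers}

\begin{lemm}\label{symm}
Under the assumption of the theorem, $u_1$ extends to a ring isomorphism $\bR\simeq\bR'$.
\end{lemm}

\begin{proof}
For $j\in\{0,1\}$, consider the Koszul complex
\[
\bR_j\longrightarrow\Hom(\bR_1,\bR_{j+1})\longrightarrow\Hom(\textstyle\bigwedge^2\bR_1,\bR_{j+2}).
\]
By Gorenstein duality, its middle cohomology is dual to $\Tor_1^{\bS}(\bR,\C)_{s-j}$. This is zero, because $\bI$ is generated by quadrics and $s-j\ge3$. The same holds for $\bR'$. Thus a linear map $\sigma\colon\bR'_1\to\bR'_{j+1}$ such that $\sigma(x)y=\sigma(y)x$ is the multiplication by a unique element of $\bR'_j$.

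For $l\in\bR_1$, the map $u_1(x)\mapsto u_2(lx)$ has this property, since $u_2(lx)u_1(y)=u_3(lxy)$. Hence $u_2(lx)=v(l)u_1(x)$ for some linear map $v\colon\bR_1\to\bR'_1$. The left side is symmetric in $l$ and $x$, so the case $j=0$ gives $v=cu_1$, with $c\ne0$. It follows that $\Sym^2u_1$ maps the quadratic relations of $\bR$ onto those of $\bR'$.
\end{proof}

\subsection{The normal module}\label{normal}
Let $\cN$ be the normal bundle of $Z$ in $\P(V)$.

\begin{lemm}\label{conormal}
The map $(I/I^2)_j\to H^0(Z,\cN^\vee(j))$ is surjective for $j\ge3$ and bijective for $j\ge4$.
\end{lemm}

\begin{proof}
Since $R$ is Koszul, the syzygies of $I$ are generated by linear syzygies and by Koszul relations (\cite{ACI}). So, with $L=\ker(\g\otimes V\to\Sym^3V)$, there is a presentation
\[
L\otimes R(-3)\longrightarrow\g\otimes R(-2)\longrightarrow I/I^2\longrightarrow0 .
\]
It gives exact sequences of homogeneous bundles
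\[
0\to K_1\to\g\otimes\cO_Z\to\cN^\vee(2)\to0,\qquad 0\to K_2\to L\otimes\cO_Z\to K_1(1)\to0 .
\]
It is enough to prove that $H^1(K_1(k))=H^1(K_2(k))=0$ for $k\ge1$.

Let $\alpha$ be the simple root that defines $Z$. The eigenvalues of $\alpha^\vee$ lie in $[-2,2]$ on $\g$ and in $[-1,1]$ on $V$. The eigenspace for $\pm3$ in $\g\otimes V$ is contained in $e_{\pm\alpha}\otimes V$, which injects into $\Sym^3V$. The eigenvalues on $L$ therefore lie in $[-2,2]$ as well. For $k\ge1$, the highest weight $\mu$ of any irreducible factor of $K_1(k)$ or $K_2(k)$ then satisfies $\langle\mu,\alpha^\vee\rangle\ge-1$. Either $\mu$ is dominant, or it becomes singular after adding the half-sum of the positive roots. In both cases, the higher cohomology vanishes by Bott's theorem.
\end{proof}

\begin{lemm}\label{vanish}
We have $h^0(\cN(-1))\le2n$ and $H^0(\cN(-2))=0$. For $1\le p\le n-2$, we have $H^p(\cN(-p-1))=H^p(\cN(-p-2))=0$.
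\end{lemm}

\begin{proof}
The affine tangent spaces of $Z$ are Lagrangian, so $\cN(-1)$ is the dual of the affine tangent bundle. This gives exact sequences
\[
0\to\Omega_Z(k)\to\cN(k-2)\to\cO_Z(k)\to0,
\]
whose extension class is a nonzero multiple of $c_1(\cO_Z(1))$. Bott's theorem gives $H^0(\Omega_Z(1))=0$, and the map $H^0(\cO_Z)\to H^1(\Omega_Z)$ is bijective. We get the first two statements, and also $H^1(\cN(-2))=0$.

The sheaves $\cO_Z(k)$ have no intermediate cohomology. It remains to see that $H^p(\Omega_Z(k))=0$ when $k\in\{-p,1-p\}$ is negative. For $p\le n-3$, this is Nakano vanishing. For $p=n-2$, the groups are dual to $H^1(T_Z(s-2))$ and $H^1(T_Z(s-3))$. These vanish by Bott's theorem, since both bundles are irreducible and globally generated.
\end{proof}

Set $\mathsf N=\Hom_{\bS}(\bI,\bR)=\Hom_R(I/I^2,\bR)$. Every constant derivation of $S$ restricts to an $S$-linear map $I\to\bR$ of degree $-1$. This defines a linear map
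\[
\partial_A\colon V^\vee\longrightarrow\mathsf N_{-1}.
\]

\begin{prop}\label{T1}
The map $\partial_A$ is bijective and $\mathsf N_{-2}=0$.
\end{prop}

\begin{proof}
Let $e\in\{1,2\}$. By Gorenstein duality, $\mathsf N_{-e}$ is dual to the part of degree $s+e$ of $(I/I^2)\otimes_R\bR$. By Lemma~\ref{conormal}, this part is the cokernel of
\[
A\otimes H^0(\cN^\vee(s+e-1))\longrightarrow H^0(\cN^\vee(s+e)).
\]
The Koszul complex of the $n$ linear forms spanning $A$ is exact on $Z$. Tensor it with $\cN^\vee(s+e)$. For $1\le i\le n-2$, the group $H^i(\cN^\vee(s+e-i-1))$ is Serre dual to $H^p(\cN(-p-e))$, with $p=n-1-i$, so it vanishes by Lemma~\ref{vanish}. The cokernel therefore injects into
\[
H^{n-1}(\cN^\vee(s+e-n))=H^0(\cN(-e))^\vee .
\]
Hence $\mathsf N_{-2}=0$ and $\dim\mathsf N_{-1}\le2n$.

It remains to show that $\partial_A$ is injective. A constant derivation is the Poisson bracket with some $v\in V$, and it is in the kernel if and only if $\g\cdot v\subset A$. If $v\ne0$, its orbit then has dimension at most $n$, so $v\in\widehat Z$ by (Z2). But then $v\in\g\cdot v\subset A$, which contradicts $A\in U$.
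\end{proof}

\subsection{Uniqueness of the extension}

\begin{proof}[Proof of Theorem~\textup{\ref{recon}}]
By Lemma~\ref{symm}, $u_1$ identifies $\bR$ with $\bR'$, and hence identifies their normal modules. The bijections $\partial_A$ and $\partial_{A'}$ agree on $(V/A)^\vee=(V/A')^\vee$, where both are given by the derivations of $\bS$. The transpose of $\partial_A^{-1}\partial_{A'}$ is therefore an automorphism $\gamma$ of $V$ that maps $A$ to $A'$ and induces $u_1$. Set $J=\gamma^{-1}(I)$. We will show that $J=I$.

The ideals $I$ and $J$ have the same image $\bI$ modulo $A$, and a basis of $A$ is a regular sequence in $S/J$. Each $q\in\bI_2$ has unique lifts $q_I\in I_2$ and $q_J\in J_2$. By the choice of $\gamma$, all partial derivatives of $\Delta(q):=q_I-q_J$ lie in $A$. In other words, $\Delta(q)\in\Sym^2A$.

Let $\sum\bar c_iq_i=0$ be a syzygy in $\bS$ between the elements of a basis of $\bI_2$. Since $\bI=I/AI$, it lifts to a syzygy $\sum c_i(q_i)_I=0$ in $S$. Then $\sum c_i\Delta(q_i)\in J$, so its class $\sum\bar c_i\otimes\Delta(q_i)$ in
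\[
A^2(S/J)/A^3(S/J)=\bR\otimes\Sym^2A
\]
is zero. This says that $\Delta$ defines an element of $\mathsf N_{-2}\otimes\Sym^2A$, which is zero by Proposition~\ref{T1}. Thus $I_2=J_2$ and $I=J$.

The map $\gamma$ preserves $I$, hence preserves the symplectic form up to a scalar (Section~\ref{facts}). It defines an element of $\Gamma$ that takes $A$ to $A'$.
\end{proof}

\section{Period maps}\label{s6}

For $A\in U$, the tangent space to the orbit $G\cdot A$ is the image of $\g=I_2$ in $\Sym^2(V/A)$. We therefore have an exact sequence
\begin{equation}\label{kappa}
0\longrightarrow\g\longrightarrow T_AU\xrightarrow{\ \kappa\ }\bR(A)_2\longrightarrow0 .
\end{equation}
In particular, all stabilizers are finite. Since $U$ is affine, the geometric quotient $U/\Gamma$ exists, and it has dimension $h_2$.

\begin{proof}[Proof of Theorem~\textup{\ref{th2}}]
The socle of $\bR(A)$ is in degree $s>2$, so a nonzero element of $\bR(A)_2$ kills neither $\bR(A)_0$ nor $\bR(A)_1$. Part (a) follows from Theorem~\ref{th1}(a) and \eqref{kappa}.

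An isomorphism of infinitesimal variations provides isomorphisms $u_j\colon\bR(A)_j\to\bR(A')_j$, for $j$ odd, and a linear map $\phi\colon T_AU\to T_{A'}U$ such that
\begin{equation}\label{ivhs}
u_3(\kappa(t)\,l)=\kappa(\phi(t))\,u_1(l)\qquad\text{for all }t\in T_AU,\ l\in\bR(A)_1 .
\end{equation}
By the remark on the socle, $\kappa(t)=0$ if and only if $\kappa(\phi(t))=0$. So $\phi$ induces an injection $u_2\colon\bR(A)_2\to\bR(A')_2$, which is bijective for dimension reasons. Theorem~\ref{recon} now gives (b). Note that we did not assume that $\phi$ is invertible.

We deduce (c) by the usual argument (compare \cite{CDT,Vo}). Cover $U$ by countably many balls and trivialize the rational local system over each of them. For each pair of balls and each invertible rational matrix, the pairs $(A,A')$ for which this matrix is an isomorphism $\sH^1_A\to\sH^1_{A'}$ of Hodge structures form an analytic set. Stratify all these sets by countably many manifolds. The critical values of their first projections lie in a countable union of submanifolds of $U$ of positive codimension. We take $A$ outside this union.

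If $\sH^1_A\simeq\sH^1_{A'}$, the corresponding stratum has a local section through $(A,A')$. We get a holomorphic germ $\sigma\colon(U,A)\to(U,A')$ and an isomorphism of variations $\sH^1\simeq\sigma^*\sH^1$. Then \eqref{ivhs} holds with $\phi=d\sigma$, and $A'\in\Gamma\cdot A$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor}}]
The Lagrangians associated with smooth quadric sections of $Y$ fill a dense open subset of $U$. Part (a) therefore follows from Theorem~\ref{th1}(b),(d) and Theorem~\ref{th2}(a),(c), with $a=4$.

For $a=2$, the source of $\bar\wp$ is $U/\Gamma$. By \cite[Theorem~1.3]{DK3}, $\bar\wp([A])$ is the intermediate Jacobian of any GM fivefold with Lagrangian $A$, and an ordinary such fivefold exists for every $A\in U$ (\cite{DK1}). Its rational Hodge structure is $\sH^1_A$ by Theorem~\ref{th1}(b),(d). By Theorem~\ref{th2}(c), the fiber of $\bar\wp$ through a very general point is that point alone. The set of points with this property is constructible, hence it contains a dense Zariski open set.
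\end{proof}

\end{document}
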